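\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\tX}{\widetilde X}
\newcommand{\tP}{\widetilde\Pi}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newenvironment{pf}{\noindent{\bf Proof:}}{\hfill$\Box$\medskip}

\begin{document}
\title{Universality of Codimension One Degenerations and the
Enumerative Geometry of Surfaces}
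\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} We prove that the codimension one
degenerations of any smooth projective variety of dimension at least
two are universal in high degree. In particular, every variety over
$\overline\Q$ is stably birational to a boundary divisor of the Hilbert
scheme of $d$-uple Veronese surfaces for all large $d$. These divisors
are enumeratively relevant. The same universality holds for the stable
compactification of the moduli space of surfaces in $\P^3$. We also
show that for every prime $p$ the characteristic numbers drop in
characteristic $p$, even when counted with multiplicity, once
$d\ge 24\log_2p+18$.

\tableofcontents
\bigskip

\noindent 2020 {\it Mathematics Subject Classification}: 14N10, 14C05,
14D06, 14J10

\section{Introduction}

This paper studies the ways in which a smooth projective variety of
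dimension at least two can break in codimension one. We show that the
resulting families of limits can have any birational complexity, and we
draw consequences for enumerative geometry. We work over $\C$ unless
another base is specified.

To count varieties by degeneration, one drops a condition and studies
the singular members of the resulting one-parameter family. For
rational curves the outcome is simple: a curve breaks into two rational
curves, and one obtains Kontsevich's recursion \cite{KM}. Vakil
\cite{V1} treated elliptic curves in $\P^N$. Coskun carried the method
to scrolls \cite{Co1} and to Del Pezzo surfaces \cite{Co2}. His
examples led him to observe that surfaces differ fundamentally from
curves, since there appears to be no bound on the complexity of the
conditions satisfied by their limits. Few further counts have been
found since. Landesman and Patel \cite{LP} proved weak interpolation
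for Del Pezzo surfaces, and Deopurkar and Patel \cite{DP} counted the
$3$-uple Veronese surfaces through $13$ points.

We make Coskun's observation precise and prove it for every variety of
dimension at least two. Three phenomena occur already in codimension
one and already for $\P^2$.

\begin{enumerate}
\item Every stable birational type over $\overline\Q$ occurs as a
  family of limits. The absolute Galois group of $\Q$ permutes these
  families faithfully.
\item The number of families of limits of the $d$-uple embedding grows
  at least exponentially in $d^2$.
\item Every prime is eventually a bad prime for the enumerative
  problem.
\end{enumerate}

\noindent{\bf Notation.} Fix an irreducible family of smooth connected
varieties $X\subset\P^r$ of dimension $n\ge2$. It may consist of a
single variety. Let $H_d$ be the closure in the Hilbert scheme of the
locus of embeddings of its general members by $|\O_X(d)|$. Let $U_d$ be
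the universal family over a dense open subset of $H_d$. A {\it boundary
divisor} is an irreducible subvariety of codimension one whose general
point represents a singular variety. \smallskip

\noindent{\bf The limits.} Our main result is Theorem \ref{main}. {\it
For every variety $Z$ over $\overline\Q$ there is an integer $d_0$,
depending only on $Z$, such that for every family as above and every
$d\ge d_0$ the space $H_d$ has a boundary divisor stably birational to
$Z\times U_d$.} The general member of this divisor is reduced and has
simple normal crossings. For Veronese varieties $U_d$ is stably
rational, so the divisor is stably birational to $Z$. For Del Pezzo
surfaces $U_d$ is unirational. In these two cases $H_d$ is a component
of the Hilbert scheme. \smallskip

\noindent{\bf Characteristic numbers.} Consider the images of $X$ in
$\P^N$, $N>n$, under subsystems of $|\O_X(d)|$, and require them to
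meet general linear spaces of codimension $n+1$. For $X=\P^2$ and $N=3$
this is the problem of counting rational surfaces through general
points, the direct analogue of Kontsevich's problem. Our divisors
cannot be avoided by changing the compactification: each of them
appears in the one-parameter family obtained by dropping one condition
(Proposition \ref{divisor}). Carried out over the Witt vectors, the
construction also shows that the answer is strictly smaller in
characteristic $p$ when $d\ge24\log_2p+18$ (Theorem \ref{drop}).
\smallskip

\noindent{\bf Example.} The seven lines of the Fano plane show that for
$d\ge30$ fewer surfaces in $\P^3$ parametrized by ternary forms of
degree $d$ pass through $4\binom{d+2}2-9$ general points in
characteristic $2$ than in characteristic $0$, even if we count with
multiplicity. Counted in the same way, the numbers of rational plane
curves are independent of the characteristic. \smallskip

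\noindent{\bf Stable hypersurfaces.} In \S6 we prove that every variety
over $\overline\Q$ is stably birational to a boundary divisor of the
Koll\'ar--Shepherd-Barron--Alexeev compactification of the moduli space
of smooth hypersurfaces of large degree in $\P^n$, for each $n\ge3$.
\smallskip

\noindent{\bf The method.} We blow up a point in the central fiber of a
smooth family, place a line arrangement in the exceptional $\P^n$, and
blow up its points and lines. The new central fiber has many
components, so one would expect it to lie in high codimension. However,
its extra automorphisms are bounded by the first order deformations of
the arrangement, and so they are paid for by the moduli of the
arrangement. Only one parameter is lost, the one that dilates the
exceptional $\P^n$. If the arrangement does not lift modulo $p^2$, then
in mixed characteristic not even this parameter is lost. \smallskip

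\noindent{\bf Earlier work.} The arrangements come from Mn\"ev's
universality theorem \cite{Mn}, in the scheme-theoretic form of
Lafforgue \cite{La} and Lee and Vakil \cite{LV}. Vakil \cite{V2} used
this theorem to find arbitrary singularities on Hilbert schemes and on
moduli spaces of surfaces. Lafforgue \cite{La} and Keel and Tevelev
\cite{KT} used it to find arbitrarily singular boundary strata in
compactified spaces of hyperplane arrangements. These are the closest
precedents. Here the general member is an arbitrary prescribed variety,
it carries no marked divisors, and the universality occurs in
codimension one. Blowing up linear spaces in the special fiber of a
projective space goes back to Mustafin \cite{Mu}; see also
\cite{CHSW}. \smallskip

Our results require $d$ to be large, so they do not concern
anticanonical embeddings. They also do not treat conditions consisting
of points alone when $N>n+1$, and they do not exclude a formula valid
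only in characteristic zero.

\section{Preliminaries}

In this section the ground field is algebraically closed of any
characteristic.

\subsection{Characteristic numbers}

Set $h=h^0(X,\O_X(d))$ for a general member $X$ of our family. For
$N>n$ let $V_d^N$ be the closure, in the projective space of Chow
forms, of the set of cycles $f_*[X]$, where $X$ is general and
$f:X\to\P^N$ satisfies $f^*\O(1)\cong\O_X(d)$. We write $V_d^N(X)$ when
the family consists of $X$ alone. Every such $f$ is a linear projection
of an embedding in $\P^{h-1}$. Allowing for the action of $\PGL_h$, we
get
\begin{equation}\label{delta}
\dim V_d^N\le\delta:=\dim H_d+(N+1)h-h^2 .
\end{equation}

The cycles meeting a linear space of codimension $n+1$ form a
hyperplane section of $V_d^N$, and these hyperplane sections have no
common point. Hence $\deg V_d^N$ counts the varieties that meet $\dim
V_d^N$ general such spaces. We call it the {\it characteristic number}.
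Over $\C$ each solution counts once, by Kleiman's theorem \cite{Kl}. In
positive characteristic solutions count with their intersection
multiplicities. We will use that the Chow form of $f_*[Y]$ varies
algebraically when $Y$ varies in a flat projective family and $f$ is a
finite morphism on that family (\cite{MFK} \S5.4).

An {\it snc variety} is a connected projective scheme with smooth
irreducible components which is \'etale locally a reduced union of
coordinate hyperplanes.

\begin{lemma}\label{project}
Let $Y\subset\P^{h-1}$ be an snc variety of dimension $n$, and let
$N>n$. A general linear map $f:Y\to\P^N$ is finite, and it maps the
components of $Y$ and of its singular locus birationally onto distinct
images. Up to isomorphism, only finitely many pairs $(Y,f)$ with these
properties have a given cycle $f_*[Y]$.
\end{lemma}

\begin{pf}
Choose a general point $y$ on each of the components in question. The
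join of $y$ with $Y$ and the embedded tangent space at $y$ have
dimension at most $n+1$, so they miss a general center of projection.
Therefore $f$ is finite and is a closed immersion over a neighborhood
of each $f(y)$.

The components $Y_i$ are the normalizations of the components of
$f_*[Y]$. A component of $Y_i\cap Y_j$ is one of the finitely many
divisors of $Y_i$ that map into $f(Y_j)$, and likewise for $Y_j$. The
gluing of these two divisors is determined, since both are the
normalization of the same image. Finally,
$\O_Y=\ker(\bigoplus\O_{Y_i}\to\bigoplus\O_{Y_i\cap Y_j})$.
\end{pf}

\subsection{Line arrangements}

An {\it arrangement} $c$ consists of finitely many distinct labeled
lines in a plane and a finite set $\Sigma$ of distinct labeled points.
We require that any two of the lines meet in $\Sigma$, that each point
of $\Sigma$ lies on one of the lines, that three of the lines form a
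triangle, and that four specified points form a projective frame. The
{\it type} of $c$ is its incidence relation.

The arrangements of a given type in $\P^2$ form the {\it realization
scheme}, which is defined over $\Z$ by the incidence equations and the
appropriate open conditions. It is the product of $\PGL_3$ with the
subscheme where the frame is standard. We use the following form of
Mn\"ev's theorem (\cite{LV} \S2.1).

\begin{theorem}\label{mnev}
For every non-empty affine scheme $Z_0$ of finite type over $\Z$ there
is a type whose realization scheme with standard frame is a non-empty
open subscheme of $Z_0\times\A^s$ for some $s$.
\end{theorem}

Let $C_2$ be a smooth, irreducible, $\PGL_3$-invariant open subscheme
of a realization scheme over the ground field. Let $C$ be the variety
of arrangements that lie in some plane of $\P^n$ and belong there to
$C_2$. It is a Zariski locally trivial bundle over $\G(2,n)$ with fiber
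$C_2$. We call $C$ a {\it smooth family of arrangements}.

\begin{corollary}\label{anyZ}
Every irreducible variety $Z$ over $\overline\Q$ is stably birational
to a smooth family of arrangements, whose type does not depend on $n$.
\end{corollary}

\begin{pf}
Take a smooth affine model of $Z$ over a number field and regard it as
a scheme over $\Q$. Apply Theorem \ref{mnev} to an integral model $Z_0$
of it over $\Z$. Over $\C$, take the component of the realization
scheme that lies over $Z$.
\end{pf}

For an arrangement $c$ in $\P^n$, define its space of first order
deformations by
$$
T_c=\Big\{(v_q,w_\ell)\in\bigoplus_{q\in\Sigma}T_q\P^n\oplus
\bigoplus_\ell H^0(N_{\ell/\P^n}) :\
v_q\equiv w_\ell(q) \bmod T_q\ell \ \text{ for } q\in\ell\Big\}.
$$

\begin{lemma}\label{tangent}
If $c$ belongs to a smooth family $C$, then $\dim T_c\le\dim C$.
\end{lemma}

\begin{pf}
The elements tangent to the plane of $c$ form the tangent space to
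$C_2$. The component of an element normal to the plane is a section of
$\O(1)^{n-2}$ on each line, and these sections agree where the lines
meet. Their values at the vertices of a triangle determine them on its
sides. They are then determined on every other line, since it meets the
triangle in at least two points. Hence
$\dim T_c\le\dim C_2+3(n-2)=\dim C$.
\end{pf}

The next lemma is von Staudt's construction of addition.

\begin{lemma}\label{staudt}
For every prime $p$ there is a smooth family of arrangements over
$\overline{\mathbb F}_p$ with at most $6\log_2p+4$ lines, all of whose
marked points are intersections of lines, and none of whose members
lifts to a local ring in which $p\ne0$.
\end{lemma}

\begin{pf}
Choose integers $1=k_0<\dots<k_j=p$ with $k_{i+1}\in\{2k_i,k_i+1\}$ and
$j\le2\log_2p$. Let $I\subset\mathbb F_p$ be the set of their residues.
Take the line at infinity and the lines $x=u$, $y=u$, $y=x+u$ for $u\in
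I$. Mark all their intersection points.

Consider a lift to the plane over a local ring, with the frame
normalized to be $(0,0)$, $(1,1)$ and the points at infinity of the two
axes. The line $x=u$ lifts to some $x=u'$, where $0'=0$ and $1'=1$. The
incidences at $(u,u)$ and $(0,u)$ force the other lines to lift to
$y=u'$ and $y=x+u'$. If $u,v,u+v\in I$, the incidence at $(u,u+v)$
gives $(u+v)'=u'+v'$. By induction the residue of $k_i$ lifts to $k_i$.
Thus $p=0$ in the ring and the lift is constant. In particular, the
realization scheme over $\overline{\mathbb F}_p$ is $\PGL_3$, which is
smooth. A lift in $\P^n$ projects to a lift in the plane.
\end{pf}

\section{The limits}

\subsection{Explicit families}\label{explicit}

\noindent{\bf Notation.} Let $R$ be a discrete valuation ring with
uniformizer $t$ and residue field $\kappa$. Let $\X\subset\P^r_R$ be
smooth and projective over $R$, with geometrically connected fibers of
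dimension $n\ge2$. Let $o$ be a $\kappa$-point of the special fiber
$X$, and let $\fm\subset\O_\X$ be its ideal. The exceptional divisor
$\Pi$ of the blow-up of $\X$ at $o$ is a $\P^n$. It meets the proper
transform of $X$ in the hyperplane $\Lambda=\P(T_oX)$.

Let $c$ be an arrangement in $\Pi$ with no marked point on $\Lambda$.
Its lines then meet $\Lambda$ transversely at distinct points. Choose
{\it weights}, by which we mean a positive integer $b_\ell$ for each
line and a subset $\Sigma'\subset\Sigma$. Choose $e$ so that $\Sigma$
imposes independent conditions on forms of degree $e-1$. Then $\Sigma$
and $\Sigma'$ are cut out in $\Pi$ by forms of degree $e$.

The forms of degree $k$ on $\Pi$ are the elements of $\fm^k/\fm^{k+1}$.
Let $\fa_\ell\subset\fm$ be the inverse image of the linear forms
vanishing on $\ell$. Let $\fa_\Sigma,\fa_{\Sigma'}\subset\fm^e$ be the
inverse images of the forms of degree $e$ vanishing on $\Sigma$ and on
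$\Sigma'$. Set
$$
\fa=\fm\,\fa_\Sigma\,\fa_{\Sigma'}\prod_\ell\fa_\ell^{b_\ell},
\qquad d_0=2e+4+2\sum_\ell b_\ell .
$$
Let $\pi:\Y\to\X$ be the blow-up of $\fa$, let $Y_c$ be its special
fiber, and let $\LL=\pi^*\O(d)\otimes\fa\O_\Y$. Here $h$ denotes
$h^0(\O(d))$ on the generic fiber.

\begin{proposition}\label{limit}
The fiber $Y_c$ is an snc variety. For $d\ge d_0$ the sections of $\LL$
embed $\Y$ in $\P^{h-1}_R$. This exhibits $Y_c$ as a non-degenerate
flat limit of the generic fiber of $\X$ embedded by $|\O(d)|$.
\end{proposition}

\begin{pf}
After we blow up $\fm$, the ideals $\fa_\Sigma$, $\fa_{\Sigma'}$ and
$\fa_\ell$ become the ideals of $\Sigma$, $\Sigma'$ and $\ell$, up to
invertible factors. So $\Y$ is obtained by blowing up first $o$, then
$\Sigma$, and then the proper transforms of the lines, which are
disjoint. Each center is smooth, lies in exactly one component of the
special fiber, and is transverse to the others. Such a blow-up keeps
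the total space regular and the special fiber reduced with simple
normal crossings.

The sheaf $\fm(1)$ is globally generated. Hence so is
$\mathfrak b(k+1)$ whenever $\fm^{k+1}\subset\mathfrak b\subset\fm^k$.
It follows that $\fa(d-1)$ is globally generated for $d\ge d_0$, so
$\LL$ is very ample. The module $H^0(\Y,\LL)$ is free of rank $h$, and
its reduction modulo $t$ injects into $H^0(Y_c,\LL)$.
\end{pf}

The components of $Y_c$ are the following.
\begin{enumerate}
\item The proper transforms $\tX$ and $\tP$ of $X$ and $\Pi$.
\item For each $q\in\Sigma$, a component $E_q$. It is a $\P^n$ blown up
  at one point for each line through $q$.
\item For each line $\ell$, a $\P^{n-1}$-bundle $E_\ell\to\ell$. Its
  fiber over $\ell\cap\Lambda$ is $E_\ell\cap\tX$, and its fiber over
  $q\in\Sigma\cap\ell$ is $E_\ell\cap E_q$.
\end{enumerate}

\noindent{\bf The size of $d_0$.} We can always take $e=|\Sigma|$.
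Suppose that there are $m$ lines and that every marked point lies on at
least two of them. The lines that miss $q\in\Sigma$ number at most
$m-2$, and together they contain $\Sigma-\{q\}$. So we can take
$e=m-1$. If all $b_\ell=1$, this gives
\begin{equation}\label{linear}
d_0=4m+2 .
\end{equation}

\noindent{\bf Varying the data.} Suppose that $\X$ varies over a smooth
$R$-scheme with irreducible special fiber $B$, and that $o$ and $c$
vary over $B$. The centers of our blow-ups are smooth over $B$, so the
blow-ups commute with restriction to $R$-points. Apply Proposition
\ref{limit} to the local ring at the generic point of $B$. After
shrinking $B$, we obtain a flat family of varieties $Y_c$ over $B$ and
a vector bundle of rank $h$ whose fibers are very ample subspaces of
$H^0(Y_c,\LL)$. Each resulting embedding is a flat limit as in the
proposition. We write $B_N$ for the variety of points of $B$ together
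with $N+1$ general sections in this subspace, taken up to a common
scalar. Thus
\begin{equation}\label{BN}
\dim B_N=\dim B+(N+1)h-1 .
\end{equation}

\subsection{Constraints on isomorphisms between limits}

From now on $\kappa$ is algebraically closed.

\begin{lemma}\label{recognize}
The variety $Y_c$ determines $\tX$, $\tP$ and the sets $\{E_\ell\}$ and
$\{E_q\}$. The pair $(Y_c,\LL)$ determines the weights. Once the
components are labeled, it determines the contraction $\tX\to X$, the
line bundle $\O_X(d)$ and the point $o$.
\end{lemma}

\begin{pf}
The only component that meets all the others is $\tP$. The dual graph
of the remaining ones is connected and bipartite, with classes
$\{E_\ell\}$ and $\{\tX\}\cup\{E_q\}$. Since $c$ contains a triangle,
$\tX$ is the only vertex adjacent to the whole opposite class.

On $E_\ell\cap\tX\cong\P^{n-1}$ the bundle $\LL$ restricts to
$\O(b_\ell)$. The degree of $E_q$ is
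$(\epsilon+\sum_{\ell\ni q}b_\ell)^n-\sum_{\ell\ni q}b_\ell^n$, where
$\epsilon=2$ for $q\in\Sigma'$ and $\epsilon=1$ otherwise. This
determines the weights.

On $\tX$ the bundle $\pi^*\O(d)$ is the twist of $\LL$ by a known
combination of the divisors cut by the other components. Its sections
contract $\tX$ to $X$, and these divisors to $o$.
\end{pf}

Fix $\X$, $o$, the type and the weights. We call an isomorphism
$Y_c\to Y_{c'}$ {\it strict} if it preserves the labels of the
components and induces the identity on $X$.

Choose $x_1,\dots,x_n$ which, together with $t$, generate $\fm$ at $o$.
The functions $z_i=x_i/t$ identify $\Pi-\Lambda$ with $\A^n_\kappa$.
They identify its first infinitesimal neighborhood with
$\A^n_{R/t^2}$. By a {\it lift} of a point or a line we mean a point or
a line of $\A^n_{R/t^2}$ reducing to it.

\begin{proposition}\label{strict}
A strict isomorphism $\phi:Y_c\to Y_{c'}$ induces on $\Pi$ a map of the
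form $\gamma(z)=\mu z+v$, with $\mu\in\kappa^*$ and $\gamma(c)=c'$.
Moreover:
\begin{enumerate}
\item The strict automorphisms of $Y_c$ with $\gamma=\mathrm{id}$ form
  a subgroup of the vector group $T_c$.
\item If $c$ does not lift to $R/t^2$, then $\mu=1$.
\end{enumerate}
\end{proposition}

\begin{pf}
We examine $\phi$ on each kind of component. \smallskip

\noindent{\bf The component $\tP$.} The divisor $\tP\cap\tX$ is the
pull-back of $\Lambda$. Hence $\phi$ descends to a projective
transformation $\gamma$ of $\Pi$, which takes $c$ to $c'$. It fixes
$\Lambda$ pointwise, so it has the stated form. \smallskip

\noindent{\bf The components $E_q$.} The complement of the other
components in $E_q$ is the affine space $A_q$ of lifts of $q$, with
coordinates $(z-\hat q)/t$ for a chosen lift $\hat q$. The sum of the
divisors cut by the other components is the pull-back of the hyperplane
at infinity. On that hyperplane $\phi$ is induced by the differential
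of $\gamma$. So $\phi:A_q\to A_{\gamma(q)}$ is an affine map whose
linear part is a scalar $\rho_q$. \smallskip

\noindent{\bf The components $E_\ell$.} After a linear change of the
$x_i$, the line $\ell$ is given by $z_i=\beta_i$ for $i\ge2$. Choose
lifts $\hat\beta_i\in R$. Over $\ell-\Lambda$, the affine bundle
$E_\ell-\tP$ has fiber coordinates $y_i=(z_i-\hat\beta_i)/t$. The lifts
of $\ell$ correspond exactly to the sections $y=w(z_1)$ with $\deg
w\le1$. They form an affine space $A_\ell$ under $H^0(N_{\ell/\Pi})$.
Near $\ell\cap\Lambda$ the fiber coordinates are instead
\begin{equation}\label{infinity}
z_1^{-2}y_i=\frac{x_i-\hat\beta_it}{x_1^2}.
\end{equation}
These restrict on $\tX$ to $x_i/x_1^2$, independently of the $\beta_i$.

The map $\phi$ preserves the fibration of $E_\ell$, since
$E_\ell\cap\tX$ is a fiber. On $E_\ell\cap\tP$ it is induced by
$\gamma$. In the corresponding coordinates on $E_{\gamma(\ell)}$ it
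therefore has the form
$$
z_1'=\mu z_1+v_1,\qquad y'=\rho_\ell\,y+w(z_1),
$$
where $w$ is a vector of polynomials and $\rho_\ell$ is a nowhere
vanishing polynomial, hence a constant. Since $\phi$ is the identity on
$\tX$, it preserves the values of the coordinates (\ref{infinity}) at
$z_1=\infty$. This forces
$$
\rho_\ell=\mu^2,\qquad \deg w\le1 .
$$
In particular, $\phi$ induces an affine map $A_\ell\to
A_{\gamma(\ell)}$. \smallskip

\noindent{\bf Gluing.} For $q\in\ell$, the affine part $A_{q,\ell}$ of
$E_q\cap E_\ell$ is the quotient of $A_q$ by the direction of $\ell$.
Evaluation at $q$ maps $A_\ell$ onto it. A lift of $q$ lies on a lift
of $\ell$ exactly when their images in $A_{q,\ell}$ agree. The maps
found above induce the same map on $A_{q,\ell}$. Consequently
$\rho_q=\rho_\ell=\mu^2$. \smallskip

If $\gamma$ is the identity, these maps are translations by vectors
$v_q$ and $w_\ell$ which agree on each $A_{q,\ell}$. They form an
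element of $T_c$, and they determine $\phi$. This proves 1.

For 2, lift $\gamma$ to a map $z\mapsto\hat\mu z+\hat v$ over $R/t^2$.
It induces compatible affine maps on the spaces of lifts, with linear
part $\mu$. Compose the maps induced by $\phi$ with their inverses. We
obtain compatible affine self-maps of all the $A_q$, $A_\ell$ and
$A_{q,\ell}$, with linear part $\mu$. If $\mu\ne1$, each has a unique
fixed point. For $q\in\ell$, the fixed points in $A_q$ and $A_\ell$
both map to the fixed point in $A_{q,\ell}$. Hence the fixed points
form a lift of $c$.
\end{pf}

\section{The boundary divisors}

\subsection{Dimension counts}

In this section $R=\C[t]_{(t)}$ and $\X=X\times\operatorname{Spec}R$,
so that $\Pi=\P(T_oX\oplus\C)$. Fix a smooth family of arrangements
$C$, weights, and $d\ge d_0$. Let $B$ be the variety of general triples
$(X,o,c)$, where $[X]\in H_d$, $o\in X$, and $c$ is an arrangement of
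the family $C$ in $\Pi$. The relative tangent bundle of $U_d$ is
Zariski locally trivial, so
\begin{equation}\label{B}
B\text{ is birational to }U_d\times C,\qquad
\dim B=\dim H_d+n+\dim C .
\end{equation}
A point of $B_{h-1}$ gives an embedding of $Y_c$ in $\P^{h-1}$. By
Proposition \ref{limit} this defines a map $B_{h-1}\to H_d$. Let $D$ be
the closure of its image. Similarly, let $D^N$ be the closure of the
image of $B_N\to V_d^N$.

\begin{proposition}\label{divisor}
$D$ is a boundary divisor of $H_d$, and $D^N$ is a divisor in $V^N_d$
for every $N>n$. The curve in $V_d^N$ defined by meeting $\dim V_d^N-1$
general linear spaces of codimension $n+1$ contains a projection of a
general member of $D$.
\end{proposition}

\begin{pf}
Fix a pair $(Y,f)$ arising from a point of $B_N$. We bound the
dimension of the set of points that give an isomorphic pair. There are
finitely many ways to label the components of $Y$. Fix one. By Lemma
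\ref{recognize} it determines an abstract triple $(X,\O_X(d),o)$. A
point of $B_N$ is then determined by the following choices.
\begin{enumerate}
\item[(i)] An embedding of $X$ by $|\O_X(d)|$. This depends on $h^2-1$
  parameters.
\item[(ii)] An identification of the projective space obtained by
  contracting $\tP\subset Y$ with $\P(T_oX\oplus\C)$, which is the
  identity on $\Lambda$. This depends on $n+1$ parameters, and it
  determines $c$.
\item[(iii)] A strict isomorphism $Y_c\to Y$ inducing this
  identification. By Proposition \ref{strict} and Lemma \ref{tangent}
  this depends on at most $\dim C$ parameters.
\end{enumerate}
Indeed, after these choices $f$ determines the $N+1$ sections up to a
common scalar. So the set has dimension at most
\begin{equation}\label{fiber}
(h^2-1)+(n+1)+\dim C .
\end{equation}

Together with (\ref{BN}) and (\ref{B}), this gives $\dim D\ge\dim
H_d-1$. By Lemma \ref{project} it also gives $\dim D^N\ge\delta-1$.
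General members of $D$ and $D^N$ are reducible, so these are proper
subvarieties of $H_d$ and $V_d^N$. In view of (\ref{delta}), both are
divisors.

Finally, $\delta-1$ hyperplane sections always meet $D^N$. General ones
from our base point free collection avoid any given proper closed
subset of $D^N$.
\end{pf}

\begin{corollary}\label{many}
Let $d\ge18$ and $m=\lfloor(d-2)/4\rfloor$. Then $H_d$ has at least
$$
2^{\binom m2}\big/m!\ =\ 2^{\,d^2/32-O(d\log d)}
$$
boundary divisors.
\end{corollary}

\begin{pf}
Take $m$ general lines, mark their intersection points, and set
$b_\ell=1$. By (\ref{linear}) we have $d\ge d_0$. A subset $\Sigma'$ is
the same as a graph on $m$ vertices. By Lemma \ref{recognize},
non-isomorphic graphs give different divisors.
\end{pf}

\subsection{Universality}

\begin{theorem}\label{main}
Let $Z$ be an irreducible variety over $\overline\Q$. There is an
integer $d_0$, depending only on $Z$, with the following property. For
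every irreducible family of smooth connected projective varieties of
dimension $n\ge2$ and every $d\ge d_0$, the space $H_d$ has a boundary
divisor $D$ stably birational to $Z\times U_d$. Its general member is
an snc variety. For every $N>n$ the projections of its members form a
divisor in $V_d^N$.
\end{theorem}

\begin{pf}
By Corollary \ref{anyZ} there is a smooth family $C$ stably birational
to $Z$. Choose the $b_\ell$ pairwise distinct, and take
$\Sigma'=\emptyset$ and $e=|\Sigma|$. Then $d_0$ depends only on $Z$.
Let $D$ be the divisor of Proposition \ref{divisor}. By (\ref{B}) the
variety $B_{h-1}$ is stably birational to $Z\times U_d$. It therefore
suffices to prove that the generic fiber $F$ of $B_{h-1}\to D$ is
rational over $K=\C(D)$. Since $D$ is a divisor, the dimension of $F$
is exactly (\ref{fiber}).

Let $Y_K$ be the generic member of $D$. Because the $b_\ell$ are
distinct, Lemma \ref{recognize} labels the $E_\ell$ canonically. An
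$E_q$ with $q$ on two or more lines is then labeled by its neighbors.
We may assume that there are no other marked points. Indeed, the
frame points in \cite{LV} are intersections of lines, and forgetting a
point that lies on a single line changes neither the smoothness nor the
stable birational type of $C$. Thus all components of $Y_K$ are defined
over $K$, and so are $X$, $\O_X(d)$ and $o$.

The variety $F$ injects into the $K$-variety $F'$ of choices (i), (ii),
(iii). The choices (i) form a trivial $\PGL_h$-torsor, since $\O_X(d)$
is defined over $K$. The choices (ii) form a torsor under
$\G_m\ltimes\G_a^n$, which is necessarily trivial. Over a point of the
product of these two torsors, the choices (iii) are empty or form a
torsor under a subgroup of $T_c$. Since $F$ has dimension
(\ref{fiber}), it dominates the product, and over the generic point of
the product the subgroup is all of $T_c$. A torsor under a vector group
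over a field is trivial. So $F'$ has exactly one component of dimension
$\dim F$, and this component is rational over $K$. The variety $F$ maps
to it injectively and dominantly, hence birationally.
\end{pf}

\begin{corollary}\label{veronese}
Fix $n\ge2$. Every irreducible variety over $\overline\Q$ is stably
birational to a boundary divisor of the Hilbert scheme component of
$d$-uple Veronese $n$-folds, for all large $d$. The group
$\mathrm{Gal}(\overline\Q/\Q)$ acts faithfully on the set of all these
boundary divisors.
\end{corollary}

\begin{pf}
Here $U_d=\PGL_h/G_o$, where $G_o=\mathrm{GL}_n\ltimes\G_a^n$ is the
stabilizer of a point of $\P^n$. The group $G_o$ is rational and its
torsors over fields are trivial. Hence $U_d$ is stably rational.

The locus of singular members of $H_d$ is defined over $\Q$, so the
Galois group permutes its components. Given $\sigma\ne1$, choose an
elliptic curve $Z$ whose $j$-invariant is moved by $\sigma$. Smooth
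projective models of the corresponding divisors $D$ and $D^\sigma$ have
Albanese varieties $Z$ and $Z^\sigma$. Hence $D\ne D^\sigma$.
\end{pf}

\noindent{\bf Remark.} For the family of Del Pezzo surfaces of a given
degree at least $3$ and a given deformation type, $U_d$ is unirational.
So every non-uniruled variety over $\overline\Q$ is the base of the
maximal rationally connected fibration of a divisor of limits of
$d$-anticanonically embedded Del Pezzo surfaces, for all large $d$.

\section{Characteristic numbers in positive characteristic}

Let $\kappa=\overline{\mathbb F}_p$. Let $R$ be its ring of Witt
vectors, so that $t=p$, and let $\overline K$ be an algebraic closure
of the fraction field.

\begin{theorem}\label{drop}
Let $\X\subset\P^r_R$ be smooth and projective, with geometrically
connected fibers of dimension $n\ge2$. Let $d\ge24\log_2p+18$. Suppose
that $h=h^0(\O(d))$ and $\alpha=\dim\Aut(\,\cdot\,,\O(d))$ take the
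same values on $X_\kappa$ as on $X_{\overline K}$. Then for every $N>n$
$$
\deg V_d^N(X_\kappa)<\deg V_d^N(X_{\overline K}).
$$
\end{theorem}

The hypotheses on $h$ and $\alpha$ ensure that the two problems have
the same number of conditions. They hold for every $p$ when
$\X=\P^n_R$. \smallskip

\begin{pf}
By Lemma \ref{project} both varieties have dimension
$\delta=(N+1)h-1-\alpha$. The second is defined over the fraction field
of $R$. Let $\mathcal V$ be its closure in the space of Chow forms over
$R$. Since $\mathcal V$ is flat, its special fiber $\mathcal V_\kappa$
has dimension $\delta$ and degree $\deg V_d^N(X_{\overline K})$.
Sections of $\O(d)$ lift from $X_\kappa$ to $\X$, so $\mathcal
V_\kappa$ contains $V_d^N(X_\kappa)$. It remains to find a second
component of dimension $\delta$.

Take the family $C$ of Lemma \ref{staudt}, with $b_\ell=1$ and
$\Sigma'=\emptyset$. By (\ref{linear}) we have $d\ge d_0$. Let $B$ be a
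small affine open subset of the variety of pairs $(o,c)$. It is smooth
of dimension $n+\dim C$, and it lifts to a smooth $R$-scheme. By
Hensel's lemma every closed point of $B$ lies on an $R$-point of the
lift. Hence the construction of \S\ref{explicit} gives a map
$B_N\to\mathcal V_\kappa$.

We bound its fibers as in Proposition \ref{divisor}. Choice (i) is now
an isomorphism of the polarized variety recovered from $Y$ with
$X_\kappa$, and it depends on $\alpha$ parameters. Choice (iii) again
depends on at most $\dim C$ parameters. Since $c$ does not lift modulo
$p^2$, Proposition \ref{strict} shows that any two identifications (ii)
that extend to strict isomorphisms differ by a translation. So choice
(ii) depends on only $n$ parameters. The image of $B_N$ therefore has
dimension at least
$$
\big(n+\dim C+(N+1)h-1\big)-\big(\alpha+n+\dim C\big)=\delta .
$$
Its general point is a reducible cycle, so its closure is different
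from $V_d^N(X_\kappa)$.
\end{pf}

\section{Stable limits of hypersurfaces}

For $n\ge3$ and $d>n+1$, let $M_d$ be the closure of the locus of
smooth hypersurfaces of degree $d$ in $\P^n$ inside the coarse moduli
space of stable varieties \cite{Ko}. Recall that an snc variety with
ample dualizing sheaf is stable.

\begin{theorem}\label{ksba}
Fix $n\ge3$. Every irreducible variety $Z$ over $\overline\Q$ is stably
birational to a boundary divisor of $M_d$ for all large $d$.
\end{theorem}

\begin{pf}
Take $X=\P^n$, fix $o$, and choose $C$ and the weights as in Theorem
\ref{main}. We shrink $C$ freely. Set
$$
H=\pi^*\O(1),\qquad \mathcal A=\fa\O_\Y,\qquad
\MM=H^{d_0}\otimes\mathcal A,\qquad \NN=H^d\otimes\mathcal A^k .
$$
The bundle $\MM$ is very ample on $Y=Y_c$. Choose $a$ so that the image
of $Y$ under $|\MM|$ is cut out by forms of degree $a$. Let $g$ bound
$\dim\Aut(Y,\MM)$. Take $k$ large, with $k\ge\max(n,2g+2)$, and then
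take any sufficiently large $d\ge kd_0$. Then $\omega_Y\otimes\NN$ is
ample. By Serre vanishing and duality,
\begin{equation}\label{vanish}
H^1(Y,\NN)=0,\qquad H^i(Y,\MM^j\otimes\NN^{-1})=0\quad
\text{for } i\le1,\ j\in\{1,a\}.
\end{equation}

Let $S\in|\NN_Y|$ be transverse to all strata of $Y$. It is an snc
variety with ample dualizing sheaf. By (\ref{vanish}) its equation
lifts to $\Y$, so $[S]\in M_d$. For the same reason
$h^0(Y,\NN)=h=\binom{n+d}n$. \smallskip

\noindent{\bf Claim 1:} Every isomorphism $S\to S'$ between two such
divisors extends uniquely to a label preserving isomorphism
$(Y_c,\MM)\to(Y_{c'},\MM)$. \smallskip

Since $n\ge3$, the divisor $S$ meets each component of $Y$, and each
non-empty intersection of two components, in an irreducible variety. So
$S$ has the same dual graph as $Y$. The variety $S\cap\tX\cap E_\ell$
is a smooth hypersurface of degree $kb_\ell$ in $\P^{n-1}$, and its
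geometric genus determines $b_\ell$. As in Lemma \ref{recognize}, the
isomorphism preserves the labels.

On each component of $S$, the bundle $\mathcal A$ is a fixed
combination of the divisors cut by the other components. The bundle $H$
is trivial on all components except $S_0=S\cap\tX$. There $H^{d-n-1}$
differs from $\omega_{S_0}$ by another such combination. By the
Lefschetz theorem $S_0$ is simply connected, so its Picard group is
torsion free. Thus the isomorphism preserves $\MM$ on each component.

A line bundle on $S$ that is trivial on each component is trivial. To
see this, scale the trivializations to agree with the one on
$S\cap\tP$. Any non-empty intersection of two other components is
connected and meets $S\cap\tP$, so they agree there as well. Hence the
isomorphism preserves $\MM|_S$.

By (\ref{vanish}) we have $H^0(S,\MM)=H^0(Y,\MM)$, and $Y$ is cut out
by the forms of degree $a$ that vanish on $S$. The claim follows.
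\smallskip

\noindent{\bf Claim 2:} A general $S$ has no non-trivial automorphisms.
\smallskip

For $\sigma\ne1$ in $\Aut(Y,\MM)$, choose points $y_0,\dots,y_g$ such
that the $2g+2$ points $y_i,\sigma y_i$ are distinct. They impose
independent conditions on $\NN$, because $\NN$ is the product of
$\MM^k$ and a globally generated bundle. An eigenvector of $\sigma$ in
$H^0(Y,\NN)$ with a given eigenvalue satisfies one linear relation for
each pair $y_i,\sigma y_i$. Hence the divisors fixed by $\sigma$ have
codimension at least $g+1$ in $|\NN_Y|$. As $\sigma$ varies, they cannot
fill a dense subset. \smallskip

Let $B'$ be the variety of pairs $(c,S)$. It has dimension $\dim C+h-1$
and is stably birational to $Z$. Let $D$ be the closure of its image in
$M_d$. By Claim 1 the fibers of $B'\to D$ are described by the choices
in Proposition \ref{divisor}, with (i) replaced by an isomorphism
$(X,o)\cong(\P^n,o)$. The latter depends on $\dim
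G_o=\dim\PGL_{n+1}-n$ parameters. Hence
$$
\dim D\ge h-1-\dim G_o-(n+1)=\dim M_d-1,
$$
and $D$ is a boundary divisor.

By Claim 2 the generic point of $D$ is represented by a stable variety
$S_K$ over $K=\C(D)$. Claim 1 gives a descent datum on $Y$. It is
effective because it preserves the ample bundle $\omega_Y(S)$. The
resulting form of $\P^n$ has the $K$-point $o$, so it is $\P^n_K$. The
choices (i) therefore form a trivial $G_o$-torsor. The last paragraph
of the proof of Theorem \ref{main} now shows that the generic fiber of
$B'\to D$ is rational over $K$. Hence $D$ is stably birational to $Z$.
\end{pf}

\begin{thebibliography}{CHSW}

\bibitem[CHSW]{CHSW} D. Cartwright, M. H\"abich, B. Sturmfels and A.
Werner, Mustafin varieties, {\it Selecta Math.} 17 (2011).

\bibitem[Co1]{Co1} I. Coskun, Degenerations of surface scrolls and the
Gromov-Witten invariants of Grassmannians, {\it J. Algebraic Geom.} 15
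(2006).

\bibitem[Co2]{Co2} I. Coskun, Degenerations of Del Pezzo surfaces and
Gromov-Witten invariants of the Hilbert scheme of conics,
arXiv:math/0407255.

\bibitem[DP]{DP} A. Deopurkar and A. Patel, Counting 3-uple Veronese
surfaces, arXiv:2411.14232.

\bibitem[KT]{KT} S. Keel and J. Tevelev, Geometry of Chow quotients of
Grassmannians, {\it Duke Math. J.} 134 (2006).

\bibitem[Kl]{Kl} S. Kleiman, The transversality of a general translate,
{\it Compositio Math.} 28 (1974).

\bibitem[Ko]{Ko} J. Koll\'ar, {\it Families of Varieties of General
Type}, Cambridge University Press, 2023.

\bibitem[KM]{KM} M. Kontsevich and Yu. Manin, Gromov-Witten classes,
quantum cohomology, and enumerative geometry, {\it Comm. Math. Phys.}
164 (1994).

\bibitem[La]{La} L. Lafforgue, {\it Chirurgie des grassmanniennes}, CRM
Monograph Series 19, Amer. Math. Soc., 2003.

\bibitem[LP]{LP} A. Landesman and A. Patel, Interpolation problems: Del
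Pezzo surfaces, arXiv:1601.05840.

\bibitem[LV]{LV} S. H. Lee and R. Vakil, Mn\"ev-Sturmfels universality
for schemes, arXiv:1202.3934.

\bibitem[Mn]{Mn} N. Mn\"ev, The universality theorems on the
classification problem of configuration varieties and convex polytopes
varieties, in {\it Lecture Notes in Math.} 1346, Springer, 1988.

\bibitem[MFK]{MFK} D. Mumford, J. Fogarty and F. Kirwan, {\it Geometric
Invariant Theory}, third edition, Springer, 1994.

\bibitem[Mu]{Mu} G. A. Mustafin, Nonarchimedean uniformization, {\it
Math. USSR Sbornik} 34 (1978).

\bibitem[V1]{V1} R. Vakil, The enumerative geometry of rational and
elliptic curves in projective space, {\it J. Reine Angew. Math.} 529
(2000).

\bibitem[V2]{V2} R. Vakil, Murphy's law in algebraic geometry:
badly-behaved deformation spaces, {\it Invent. Math.} 164 (2006).

\end{thebibliography}
\end{document}
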